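\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=30truemm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbf{G}}
\renewcommand{\H}{\mathbf{H}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\Lef}{\mathrm{Lef}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\backslash}
\newcommand{\tl}[1]{\tilde{#1}}
\newcommand{\pair}[1]{\langle #1\rangle}

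\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Multiplicities and base change of periods]
{Multiplicities for spherical varieties of unramified unitary groups and base change of periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that local periods commute with unramified base change.
For any affine homogeneous spherical variety of a $p$-adic reductive group,
the Lefschetz number of Frobenius on the periods of a base change
is given by Euler--Poincar\'e multiplicities over the ground field.
For unramified unitary groups and every reductive spherical subgroup,
this expresses the Euler--Poincar\'e multiplicity of each member of a tempered $L$-packet in terms of $\GL_N$.
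The proof uses a fundamental lemma for compact groups modelled on those of newform theory.
\end{abstract}

\maketitle

\section{Introduction}
A basic problem in harmonic analysis on $p$-adic groups is to decide
which members of an $L$-packet have \emph{periods},
i.e., linear forms invariant under a given spherical subgroup.
The model for an answer is the local Gan--Gross--Prasad (GGP) conjecture \cite{GGP}.
We recall some of what is known.

\begin{itemize}
\item
Waldspurger \cite{W} and Beuzart-Plessis \cite{BP} proved the tempered GGP conjecture
for orthogonal and unitary groups, respectively, by local trace formulas and endoscopy.
\item
Wan--Zhang \cite{WZ} studied further strongly tempered models by this method,
which requires a trace formula for each model.
\item
Prasad \cite{P} proposed to count periods by an Euler--Poincar\'e characteristic,
and Wan \cite{Wan} conjectured a general formula for it in terms of germs of characters.
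\item
Over finite fields, Gan--Gross--Prasad \cite{GGP2} used Shintani descent
to pass from branching laws for general linear groups to those for unitary groups.
\end{itemize}
\vskip 10pt

Here we treat all reductive spherical subgroups of unramified unitary groups at once.
Let $F$ be a finite extension of $\mathbb{Q}_p$, with $p$ arbitrary,
and let $\G$ be a connected reductive group over $F$.
By a \emph{spherical variety} we always mean an affine homogeneous spherical $\G$-variety $\X$ over $F$,
such as $\G/\H$ for a reductive, possibly disconnected, spherical subgroup $\H$.
Put $G=\G(F)$ and $X=\X(F)$.
For a smooth representation $\pi$ of $G$, set
\[
\HH_i(X,\pi)=\bigoplus_{x\in G\bs X}\HH_i(G_x,\pi).
\]
Here $G_x$ is the stabilizer of $x$, and $\HH_i(G_x,\pi)$ is smooth homology,
whose dual is $\mathrm{Ext}^i_{G_x}(\pi,\C)$.
If $\pi$ has finite length, then $\bigoplus_i\HH_i(X,\pi)$ is finite dimensional
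(see Proposition \ref{key}), and we put
\[
m(X,\pi)=\dim\HH_0(X,\pi),\qquad \EP(X,\pi)=\sum_i(-1)^i\dim\HH_i(X,\pi).
\]
Let $E/F$ be a finite unramified extension with Frobenius $\sigma$.
For a finite length representation $\Pi$ of $\G(E)\rtimes\Gal(E/F)$,
the element $\sigma$ acts on $\HH_i(\X(E),\Pi)$ by transport of structure.
We define the \emph{Lefschetz number}
\[
\Lef(\X(E),\Pi)=\sum_i(-1)^i\tr\bigl(\sigma;\HH_i(\X(E),\Pi)\bigr).
\]
A class $b\in\HH^1(F,\G)$ twists $(\G,\X)$ into a pure inner form $(\G_b,\X_b)$.
\vskip 10pt

Suppose first that $[E:F]=2$ and that $\G=\U_N$ is the quasi-split unitary group for $E/F$,
so that $\G(E)=\GL_N(E)$.
We view a tempered $L$-parameter $\phi$ as an $N$-dimensional representation of $W_E\times\SL_2(\C)$.
Let $S_\phi$ be its centralizer and $A_\phi=\pi_0(S_\phi)$.
The members $\pi(\phi,\eta)$ of the Vogan $L$-packet are indexed by the characters $\eta$ of $A_\phi$,
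and $\pi(\phi,\eta)$ is a representation of a pure inner form $G_{b(\eta)}$.
Represent each element of $A_\phi$ by some $s\in S_\phi$ with $s^2=1$,
and let $\phi=\phi^+\oplus\phi^-$ be the decomposition into eigenspaces of $s$.
Let $\Pi(\phi,s)$ be the representation of $\GL_N(E)$ with parameter
\[
\bigl(\phi^+\oplus(\phi^-\otimes\chi)\bigr)\otimes\chi^{N-1},
\]
where $\chi$ is the unramified quadratic character of $E^\times$.
We let $\sigma$ act on it by the Whittaker normalized intertwining operator.
For a product of unitary groups, these definitions are made factor by factor.

\begin{thm}\label{main1}
Let $\G$ be a product of quasi-split unitary groups for the unramified quadratic extension $E/F$,
and let $\X$ be any spherical variety of $\G$.
Then, for every tempered $\phi$ and every character $\eta$ of $A_\phi$,
\[
\EP\bigl(X_{b(\eta)},\pi(\phi,\eta)\bigr)
=\frac{1}{|A_\phi|}\sum_{s\in A_\phi}\eta(s)\,\Lef\bigl(\X(E),\Pi(\phi,s)\bigr).
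\]
\end{thm}

For supercuspidal packets we obtain statements about the periods themselves.
In particular, multiplicity one for general linear groups always forces a dichotomy of GGP type.

\begin{thm}\label{main2}
In Theorem \ref{main1}, suppose that $\phi$ is discrete and trivial on $\SL_2(\C)$.
Put $m(\eta)=m(X_{b(\eta)},\pi(\phi,\eta))$.
\begin{enumerate}
\item
The formula of Theorem \ref{main1} computes $m(\eta)$.
\item
If $m(\eta)>0$ for some $\eta$, then $m(\X(E),\Pi(\phi,1))>0$.
\item
Assume that $m(\X(E),\Pi)=1$ for all irreducible tempered representations $\Pi$ of $\G(E)$.
Then $\sum_\eta m(\eta)=1$.
For the unique $\eta$ with $m(\eta)=1$,
the sign $\eta(s)$ is the eigenvalue of $\sigma$ on the period of $\Pi(\phi,s)$.
\end{enumerate}
\end{thm}

Our starting point is the work of Atobe--Oi--Yasuda \cite{AOY} on newforms for $\U_{2n+1}$;
see \cite{At,D} for later developments.
By a fundamental lemma for their compact groups,
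they identify the number of fixed vectors in an $L$-packet with a trace of $\sigma$,
and they then quote the GGP conjecture to locate these vectors.
Up to conjugation and the center, their groups of even level
are the products of $\U_{2n}(\oo_F)$ with principal congruence subgroups.
We argue in the opposite direction.
For any $\X$, we show that the periods are computed by a finite complex of vectors fixed by groups of this shape,
and we prove a fundamental lemma for the whole complex.
\vskip 10pt

This works for every $\G$ and every degree $[E:F]$.
A family $(\pi_b)_b$ of virtual representations of the groups $G_b$
is called a \emph{Shintani descent} of $\Pi$
if the base change character identity holds on compact elements (Definition \ref{descent}).

\begin{thm}[Theorem \ref{BC}]\label{main3}
Let $\G$ be any connected reductive group over $F$, let $\X$ be a spherical variety,
and let $E/F$ be a finite unramified extension.
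Let $(\pi_b)_b$ be a Shintani descent of $\Pi$.
If $\HH^1(E,\G)$ is trivial, then
\[
\Lef(\X(E),\Pi)=\sum_{b\in\HH^1(F,\G)}\EP(X_b,\pi_b).
\]
In general, the same formula holds after averaging the right hand side
over twists by the characters of $\HH^1(E,\G)$.
\end{thm}

The finite complex is a relative version of the coefficient systems of Schneider--Stuhler \cite{SS}.
The matching of orbital integrals adapts Kottwitz's argument \cite{K1} for unit elements.
Finiteness of multiplicities is due to Delorme \cite{De} for symmetric varieties
and to Sakellaridis--Venkatesh \cite{SV} for wavefront varieties of split groups;
for higher homology, see Aizenbud--Sayag \cite{AS}.
We do not use these results, since we need one complex that works over $E$ and for all $G_b$ simultaneously.

No relative trace formula and no classification of spherical varieties enters our proofs.
Theorem \ref{main3} is purely local.
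Theorems \ref{main1} and \ref{main2} also use the endoscopic classification \cite{Mok,KMSW},
and so, like \cite{AOY}, they inherit its dependence on the stabilized twisted trace formula.
We do not treat ramified extensions or non-reductive stabilizers,
and we do not evaluate the Lefschetz numbers in terms of root numbers for general $\X$.
\vskip 10pt

Section \ref{sec.match} proves the fundamental lemma
and reduces Theorem \ref{main3} to Proposition \ref{key}, which is proved in Section \ref{sec.finite}.
Section \ref{sec.LLC} deals with unitary groups.
Appendix \ref{app} contains the only property of spherical varieties that we need.

\subsection*{Notation}
Let $L$ be the completion of the maximal unramified extension of $F$, with Frobenius $\sigma$.
Let $F_d\subset L$ be the extension of degree $d$, and write $E=F_l$.
We denote the ring of integers of a field $k$ by $\oo_k$.
The Lie algebra of $\G$ is $\g$, and $\h^\perp\subset\g^*$ is the annihilator of a subspace $\h\subset\g$.
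An element of $\g^*$ is \emph{nilpotent} if it vanishes on a Borel subalgebra over the algebraic closure.
Representations are smooth and complex.
A virtual representation is a finite $\C$-linear combination of irreducible ones.

\section{Matching of orbital integrals and Shintani descent}\label{sec.match}
In this section $\G$ and $l$ are arbitrary.
We fix a spherical variety $\X$, embedded as a closed orbit in a rational representation $V$ of $\G$ over $F$.

\subsection{Pure inner forms}
Put $\Gamma=\G(L)\rtimes\sigma^{\Z}$, and call $d$ the \emph{degree} of $g\sigma^d$.
The group $\Gamma$ acts on $\X(L)$ and on the extended Bruhat--Tits building $\BB$ of $\G$ over $L$.
An element is \emph{bounded} if it has a bounded orbit in $\BB$.
A product of two commuting bounded elements is bounded.

We use the following facts from \cite{K2}.
For $d\geq1$, an element of degree $d$ is bounded exactly when its Newton point is trivial.
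The $\G(L)$-conjugacy classes of such elements form the set $\HH^1(F_d,\G)$.
The Kottwitz homomorphism
\[
\kappa_d\colon\G(L)\rightarrow\pi_1(\G)_{\Gal(\overline F/F_d)}
\]
identifies this set with the torsion subgroup of the target, by $g\sigma^d\mapsto\kappa_d(g)$.
For a bounded $\tau$ of degree $d$, the sets of fixed points $G^\tau=\G(L)^\tau$ and $X^\tau=\X(L)^\tau$
are the $F_d$-points of the corresponding twists of $\G$ and $\X$.
By unramified descent, $\BB^\tau$ is the extended building of $G^\tau$.

Choose a representative $\tau_b$ of degree one for each $b\in\HH^1(F,\G)$,
taking $\sigma$ for the trivial class.
Put $\TT=\{\tau_b\}_b\cup\{\sigma^l\}$.
Thus the pairs $(G^\tau,X^\tau)$ for $\tau\in\TT$ are the $(G_b,X_b)$ and $(\G(E),\X(E))$.
Each $G^\tau\bs X^\tau$ is finite.

\subsection{Compact groups}
\begin{lem}\label{lattice}
There exist a $\Gamma$-invariant triangulation of $\BB$ by affine simplices,
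and $\oo_L$-lattices $M_y\subset\g^*(L)$ and $V_y\subset V(L)$ for $y\in\BB$, with the following properties.
\begin{enumerate}
\item
Each apartment is a locally finite subcomplex, and there are finitely many $\G(L)$-orbits of simplices.
An element of $\Gamma$ which stabilizes a simplex fixes it pointwise.
\item
The maps $y\mapsto M_y$ and $y\mapsto V_y$ are $\Gamma$-equivariant and constant on open simplices.
\item
For $Y\in\g^*(L)$ and $v\in V(L)$, the sets $\{y\mid Y\in M_y\}$ and $\{y\mid v\in V_y\}$ are closed and convex.
\item
For $\tau\in\TT$, every $x\in X^\tau$ lies in $V_y$ for some $y\in\BB^\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a faithful representation $W$ of $\G$ over $F$ containing $\g^*\oplus V$.
By \cite[Theorem 2.2.1]{La}, there is a $\Gamma$-equivariant toral map
from $\BB$ to the space of norms on $W(L)$.
Let $W_y$ be the unit ball of the norm attached to $y$.
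Being toral means that on the apartment $\mathcal A$ of a maximal $L$-split torus $\mathbf S$ we have
\[
W_y=\bigoplus_i\varpi^{\lceil a_i(y)\rceil}\oo_Le_i.
\]
Here $\varpi$ is a uniformizer, the $e_i$ are weight vectors,
and $a_i$ is an affine function whose linear part is, up to sign, the weight of $e_i$.
Put $M_y=W_y\cap\g^*(L)$ and $V_y=W_y\cap V(L)$.
Since any two points lie in an apartment, (3) holds.

Cut $\mathcal A$ along its walls, the hyperplanes $a_i=n$ for $n\in\Z$,
and their images under the stabilizer of $\mathcal A$ in $\Gamma$.
This family is locally finite,
because the translations by $X_*(\mathbf S)$ have finite index
in the group of transformations of $\mathcal A$ induced by the stabilizer.
The cells are bounded because $W$ is faithful.
Transport this decomposition by $\G(L)$.
The result is well-defined, since one apartment can be carried to another
by an element fixing their intersection.
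Its barycentric subdivision satisfies (1) and (2).
To get (4), multiply all $V_y$ by one sufficiently negative power of $p$.
\end{proof}

We fix these data and $\Gamma$-invariant orientations of the simplices.
For $\tau\in\TT$, the building $\BB^\tau$ is a locally finite subcomplex
with finitely many $G^\tau$-orbits of simplices.
Write $M_c$ and $V_c$ for the lattices on the interior of a simplex $c$,
and $\g_c\subset\g(L)$ for the dual lattice of $M_c$.
If $c'$ is a face of $c$, then $M_c\subset M_{c'}$ by (3), so that $\g_c\supset\g_{c'}$.
Set
\[
G_{c,r}=\exp(p^r\g_c).
\]
We only use integers $r$ so large that, for all $c$,
this is a subgroup of $\G(L)$ fixing $c$,
the exponential induces group isomorphisms $\g_c/p\g_c\cong G_{c,r}/G_{c,r+1}$,
and $p^r\g_c$ maps $V_c$ into $p^2V_c$.

Suppose that $\tau\in\Gamma$ has positive degree and stabilizes $c$ and a Lie subalgebra $\mathfrak a\subset\g(L)$.
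Then $\tau-1$ is surjective on the lattice $\mathfrak a\cap\g_c$, by Lang's theorem.
Successive approximation shows that
\begin{equation}\label{lang}
u\mapsto u^{-1}\tau(u)\quad\text{is surjective on }\exp\bigl(p^r(\mathfrak a\cap\g_c)\bigr).
\end{equation}

\subsection{Norm correspondence}
For $\delta\in\G(E)$, put $\tl\delta=\delta\sigma\in\Gamma$ and
\[
N(\delta)=\tl\delta^{\,l}\sigma^{-l}=\delta\sigma(\delta)\cdots\sigma^{l-1}(\delta).
\]
This element commutes with $\tl\delta$.
Suppose that it is \emph{compact}, i.e., that it lies in a compact subgroup of $\G(E)$.
Then $\tl\delta$ is bounded, so $g\tl\delta g^{-1}=\tau_b$ for some $g\in\G(L)$ and a unique $b$.
The element $\gamma=gN(\delta)g^{-1}$ lies in $G_b$, and its conjugacy class does not depend on $g$.
We write $\delta\leftrightarrow(b,\gamma)$ if, in addition, $\gamma$ is strongly regular semisimple.
Let $b_E\in\HH^1(E,\G)$ be the restriction of $b$.

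\begin{lem}\label{norm}
The relation $\delta\leftrightarrow(b,\gamma)$ is a bijection between
\begin{itemize}
\item
the $\G(E)$-conjugacy classes of $\tl\delta\in\G(E)\sigma$ with $N(\delta)$ compact and strongly regular; and
\item
the pairs of $b\in\HH^1(F,\G)$ and a conjugacy class of compact strongly regular $\gamma\in G_b$
with $\kappa_l(\gamma)=b_E$.
\end{itemize}
It identifies the centralizer of $\tl\delta$ in $\G(E)$ with the centralizer $T$ of $\gamma$ in $G_b$,
and it preserves the measures in the Weyl integration formulas.
\end{lem}
\begin{proof}
The map $(\tau,\gamma)\mapsto(\gamma^{-1}\tau^l,\tau)$ is a $\G(L)$-equivariant bijection
from commuting pairs of bounded elements of degrees $(1,0)$ to those of degrees $(l,1)$.
It sends $(\tl\delta,N(\delta))$ to $(\sigma^l,\tl\delta)$, and it preserves the group generated by the pair.
Moreover, $\gamma^{-1}\tau_b^l$ is conjugate to $\sigma^l$ if and only if $\kappa_l(\gamma)=b_E$.
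This proves everything except the claim on measures.

Fix a Haar measure $dt$ on $T$, and use it for the orbital integrals on both sides.
Let $\mathfrak t$ be the Lie algebra of $T$.
For $t\in T$ near $1$, the maps $t\mapsto t\tl\delta$ and $t\mapsto t\gamma$
are charts on the two spaces of conjugacy classes.
In these charts the Weyl measures are $D(t\tl\delta)\,dt$ and $D(t\gamma)\,dt$, where
\[
D(\tl\delta)=|\det(1-\Ad\,\tl\delta;\g(E)/\mathfrak t)|_F,\qquad
D(\gamma)=|\det(1-\Ad\,\gamma;\mathrm{Lie}(G_b)/\mathfrak t)|_F.
\]
Since $\Ad\,\tl\delta$ is $\sigma$-semilinear on $\g(E)$ with $l$-th power $\Ad\,N(\delta)$, we have
$\det_F(1-z\Ad\,\tl\delta)=\det(1-z^l\Ad\,\gamma)$.
Hence
\begin{equation}\label{disc}
D(\tl\delta)=|l|_F^{\dim T}D(\gamma).
\end{equation}
By \eqref{lang}, the pair $(t\tl\delta,N(t\delta))=(t\tl\delta,t^lN(\delta))$
is conjugate to $(\tl\delta,t^lN(\delta))$ for $t$ near $1$.
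So our bijection is $t\mapsto t^l$ in the charts.
Its Jacobian is $|l|_F^{\dim T}$, which matches \eqref{disc}.
\end{proof}

Let $\Pi$ be a finite length representation of $\G(E)\rtimes\Gal(E/F)$.
Its character $\Theta_\Pi$ on $\G(E)\sigma$ is a locally integrable function,
locally constant on the regular set \cite{Cl}.

\begin{defi}\label{descent}
A family $(\pi_b)_b$ of virtual representations of the groups $G_b$ is a \emph{Shintani descent} of $\Pi$ if
$\Theta_\Pi(\tl\delta)=\Theta_{\pi_b}(\gamma)$ whenever $\delta\leftrightarrow(b,\gamma)$.
\end{defi}

For example, a tempered irreducible representation of $\GL_N(F)$
is a Shintani descent of its base change \cite[Chapter 1, Theorem 6.2]{AC}.

\subsection{Matching of orbital integrals}
Let $\Xi$ be a $\Gamma$-set with a $\Gamma$-invariant function $\dim\colon\Xi\rightarrow\Z$.
We call $\Xi$ \emph{admissible} if, for each $\tau\in\TT$,
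the group $G^\tau$ acts on $\Xi^\tau$ with finitely many orbits and compact open stabilizers $K_\xi$.
In this case we choose orbit representatives and define
\begin{align*}
f_b&=\sum_{\xi\in G_b\bs\Xi^{\tau_b}}\frac{(-1)^{\dim\xi}}{\vol(K_\xi)}\one_{K_\xi}\in C_c^\infty(G_b),\\
\tl f&=\sum_{\xi\in\G(E)\bs\Xi^{\sigma^l}}\frac{(-1)^{\dim\xi}}{\vol(K_\xi)}\one_{\tl K_\xi}\in C_c^\infty(\G(E)\sigma).
\end{align*}
Here $\tl K_\xi$ is the set of elements of $\G(E)\sigma$ fixing $\xi$.
It is empty or a coset of $K_\xi$, and its elements have compact norm.

Put $A=\HH^1(E,\G)$.
Extend each character $\omega$ of $A$ to the target of $\kappa_l$,
and view it as a character of $G_b$ via $\kappa_l$.

\begin{prop}\label{FL}
Let $\Xi$ be admissible.
\begin{enumerate}
\item
If $\delta\leftrightarrow(b,\gamma)$, then the orbital integrals satisfy $O_{\tl\delta}(\tl f)=O_\gamma(f_b)$.
\item
If $(\pi_b)_b$ is a Shintani descent of $\Pi$, then
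\[
\tr\Pi(\tl f)=\frac1{|A|}\sum_{\omega\in\widehat A}\sum_b\omega(b_E)^{-1}\tr(\pi_b\otimes\omega)(f_b).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Decomposing $G_b$ into double cosets for $K_\xi$ and $T$, we get
\[
O_\gamma(f_b)=\sum_{\xi\in T\bs\Xi^{\pair{\tau_b,\gamma}}}\frac{(-1)^{\dim\xi}}{\vol(T\cap K_\xi)}.
\]
The same computation expresses $O_{\tl\delta}(\tl f)$ by the fixed points of $\pair{\sigma^l,\tl\delta}$.
This group equals $\pair{\tl\delta,N(\delta)}$, which is conjugate to $\pair{\tau_b,\gamma}$.
Hence (1) holds.

By (1) and Lemma \ref{norm}, $\tr\Pi(\tl f)$ is the sum over $b$ of the integrals of $\Theta_{\pi_b}f_b$
over the set $\kappa_l(\gamma)=b_E$.
On the support of $f_b$ we have $\kappa_l(\gamma)\in A$.
So (2) follows from the orthogonality of characters.
\end{proof}

For $\G$ unramified and $\Xi=\G(L)/\G(\oo_L)$, assertion (1) is the theorem of \cite{K1}.
The set which sees periods is
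\[
\Xi_r=\{(c,\mathcal O)\mid c\text{ is a simplex of }\BB,\
\mathcal O\text{ is a $G_{c,r}$-orbit in }\X(L)\cap V_c\},
\]
with $\dim(c,\mathcal O)=\dim c$.

\begin{lem}\label{Xi}
The $\Gamma$-set $\Xi_r$ is admissible.
For $\tau\in\TT$, the $G^\tau$-orbits in $\Xi_r^\tau$ correspond bijectively
to the $G^\tau$-orbits of pairs $(c,x)$ with $c\subset\BB^\tau$ and $x\in X^\tau\cap V_c$.
The stabilizer of $(c,G_{c,r}x)$ is
\[
K_r(c,x)=H_c\,G_{c,r}^\tau,
\]
where $H$ is the stabilizer of $x$ in $G^\tau$ and $H_c$ is the stabilizer of $c$ in $H$.
\end{lem}
\begin{proof}
Suppose that $\tau$ fixes $(c,\mathcal O)$.
By \eqref{lang} for $\mathfrak a=\g(L)$, it fixes some $x\in\mathcal O$.
For $Z\in p^r\g_c$, the operator $\exp(Z)-1$ on $V_c$ is the product of an invertible operator and $Z$.
Hence the stabilizer of $x$ in $G_{c,r}$ is $\exp(p^r(\mathfrak a\cap\g_c))$ with $\mathfrak a=\{Z\mid Zx=0\}$.
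By \eqref{lang} for this $\mathfrak a$, the set $\mathcal O^\tau$ is a single $G^\tau_{c,r}$-orbit.
This gives the bijection and the stabilizers.
Finally, $X^\tau\cap V_c$ is compact because $\X$ is closed in $V$,
and the $G_{c,r}^\tau$-orbits in it are open because $\X$ is homogeneous.
So there are finitely many orbits.
\end{proof}

\subsection{Base change of periods}
Let $\tau\in\TT$ and $x\in X^\tau$, with stabilizer $H\subset G^\tau$.
By Lemmas \ref{lattice} and \ref{Xi},
\[
\BB_x=\{y\in\BB^\tau\mid x\in V_y\}
\]
is a nonempty convex subcomplex with finitely many $H$-orbits of simplices.
For a representation $\pi$ of $G^\tau$, the chain complex $C_*(x,\infty)=C_*(\BB_x)\otimes\pi$
is therefore a resolution of $\pi|_H$.
Its terms are projective, being sums of representations compactly induced from the compact open subgroups $H_c$.
It is the increasing union of the subcomplexes
\[
C_i(x,r)=\bigoplus_{c\subset\BB_x,\ \dim c=i}\pi^{G^\tau_{c,r}}.
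\]
The next statement is the heart of the matter. Its proof occupies Section \ref{sec.finite}.

\begin{prop}\label{key}
Let $\pi$ have finite length.
For all sufficiently large $r$, the map of coinvariants $C_*(x,r)_H\rightarrow C_*(x,\infty)_H$ is a quasi-isomorphism.
Thus $\HH_*(H,\pi)$ is the homology of a bounded complex with the finite dimensional terms
\[
C_i(x,r)_H\cong\bigoplus_{c\in H\bs\BB_x,\ \dim c=i}\pi^{K_r(c,x)}.
\]
\end{prop}

\begin{thm}\label{BC}
If $(\pi_b)_b$ is a Shintani descent of $\Pi$, then
\[
\Lef(\X(E),\Pi)=\frac1{|A|}\sum_{\omega\in\widehat A}\ \sum_{b\in\HH^1(F,\G)}
\omega(b_E)^{-1}\,\EP(X_b,\pi_b\otimes\omega).
\]
\end{thm}
\begin{proof}
Only finitely many representations and finitely many orbits of points $x$ are involved.
Take $r$ such that Proposition \ref{key} holds for all of them,
and let $f_b$ and $\tl f$ be attached to $\Xi_r$.
By Lemma \ref{Xi},
\[
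\tr(\pi_b\otimes\omega)(f_b)=\EP(X_b,\pi_b\otimes\omega).
\]
For $\tau=\sigma^l$, the homology $\HH_*(\X(E),\Pi)$ is computed by the complex
\[
\Bigl(\bigoplus_{x\in\X(E)}C_*(x,r)\Bigr)_{\G(E)}.
\]
This holds $\sigma$-equivariantly, since all our choices are $\Gamma$-invariant.
The operator $\sigma$ permutes the summands $\Pi^{K_r(c,x)}$ as it permutes the orbits of pairs $(c,x)$.
Put $\xi=(c,G_{c,r}x)$.
If the orbit of $(c,x)$ is not $\sigma$-stable, it does not contribute to the trace, and $\tl K_\xi$ is empty.
Otherwise some $\tl\delta\in\G(E)\sigma$ fixes $(c,x)$.
Then $\tl K_\xi=K_\xi\tl\delta$, and $\sigma$ acts on the summand by $\Pi(\tl\delta)$,
with trace $\vol(K_\xi)^{-1}\tr\Pi(\one_{\tl K_\xi})$.
Hence $\Lef(\X(E),\Pi)=\tr\Pi(\tl f)$, and Proposition \ref{FL} (2) gives the theorem.
\end{proof}

\section{Periods at finite level}\label{sec.finite}
We now prove Proposition \ref{key}.
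Fix $\tau$ and $x$, and let $k$ be the fixed field of $\tau$ in $L$.
In this section the symbols $\g$, $\g_c$, $M_c$ and $G_{c,r}$ denote the $\tau$-fixed points of the objects above.
Simplices are always simplices of $\BB_x$.
Let $\h$ be the Lie algebra of $H$,
and let $\psi$ be a character of $k$ whose conductor is $\oo_k$.

\subsection{Characters of small subgroups}
Fix a vertex $y$ and an integer $n>0$.
For large $r$, the Campbell--Hausdorff formula shows that $Z\mapsto\exp(p^rZ)$ induces a group isomorphism
$p^{-n}\g_y/p^n\g_y\cong G_{y,r-n}/G_{y,r+n}$.
Hence
\begin{equation}\label{decomp}
\pi^{G_{y,r+n}}=\bigoplus_{Y\in p^{-n}M_y/p^nM_y}\pi_Y,
\end{equation}
where $\exp(p^rZ)$ acts on $\pi_Y$ by $\psi(\pair{Y,Z})$.
The following observation goes back to Howe and Harish-Chandra.

\begin{lem}\label{howe}
For large $r$, if $\pi_Y\neq0$, then $Y+p^nM_y$ contains a nilpotent element.
\end{lem}
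\begin{proof}
Up to a positive factor, $\dim\pi_Y$ is the value of the distribution $\Theta_\pi\circ\exp$
at the function $p^rZ\mapsto\psi(-\pair{Y,Z})\one_{p^{-n}\g_y}(Z)$.
The Fourier transform of this function is supported in $p^{-r}(Y+p^nM_y)$.
Near $0$, the distribution $\Theta_\pi\circ\exp$ is a linear combination
of Fourier transforms of nilpotent orbital integrals \cite{HC}.
The assertion follows.
\end{proof}

\begin{lem}\label{move}
There exist $D>0$ and an integer $t_*$ with the following property.
For every vertex $y$ and every nilpotent
$Y\in p^{-1}M_y\cap(\h^\perp+p^{t_*}M_y)$,
there is $y'\in\BB_x$ at distance at most $D$ from $y$ such that $Y\in M_{y'}$.
\end{lem}
\begin{proof}
There are finitely many $H$-orbits of vertices, so we may fix $y$.
Let $\Omega$ be the compact set of nilpotent elements of $p^{-1}M_y$.
By Lemma \ref{unstable}, the $H$-orbit of each $Y\in\Omega\cap\h^\perp$ meets $M_y$.
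So finitely many open sets $M_{h_1y},\dots,M_{h_my}$ with $h_j\in H$ cover $\Omega\cap\h^\perp$.
The compact sets $\Omega\cap(\h^\perp+p^tM_y)$ decrease to $\Omega\cap\h^\perp$ as $t\to\infty$.
Hence one of them is covered by the same open sets.
\end{proof}

\subsection{Local acyclicity}
Put $Q=C_*(x,r+1)/C_*(x,r)$.
Its term at a simplex $c$ is $Q_c=\pi^{G_{c,r+1}}/\pi^{G_{c,r}}$.
For an integer $t\geq0$ and for $r$ large compared with $t$, the group
\[
H_c(t)=\exp\bigl(p^{r-t}(\h\cap\g_c)\bigr)
\]
is a normal subgroup of $H_c$, and it contains $H_{c'}(t)$ for each face $c'$ of $c$.
So the spaces $Q(t)_c=Q_c^{H_c(t)}$ form an $H$-stable subcomplex $Q(t)\subset Q$, which shrinks as $t$ grows.
Since $H_c$ is compact,
\begin{equation}\label{coinv}
Q(t)_H\xrightarrow{\ \sim\ }Q_H.
\end{equation}

Let $\rho>0$ bound the diameters of the simplices.
Write $B(y,R)$ for the union of the closed simplices contained in the closed ball of radius $R$ about $y$.
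It is a finite complex.

\begin{lem}\label{local}
Given $R>0$ and $t'\geq0$, there is $t\geq t'$ such that, for all large $r$ and all vertices $y$, the inclusion
\[
Q(t)|_{B(y,R)}\longrightarrow Q(t')|_{B(y,R+D+\rho)}
\]
induces zero on homology.
\end{lem}
\begin{proof}
Again we may fix $y$.
Put $B=B(y,R)$ and $B'=B(y,R+D+\rho)$.
Choose $t\geq\max(t',t_*)$ such that $p^tM_c\subset p^{t'}M_{c'}$ for all $c,c'\subset B'$.
Then choose $n$ such that $p^n\g_y\subset p\g_c$ and $p^{-t}\g_c\subset p^{-n}\g_y$ for all $c\subset B'$.
Let $r$ be large.
By Lemma \ref{howe}, we may index the nonzero summands of \eqref{decomp} by nilpotent elements $Y$.
For $c\subset B'$, the space $Q(t)_c$ is the sum of those $\pi_Y$ for which
\[
Y\in p^{-1}M_c,\qquad Y\notin M_c,\qquad Y\in\h^\perp+p^tM_c,
\]
and similarly for $t'$.
Both complexes, and the map between them, are direct sums over $Y$.

Fix a $Y$ which occurs in $Q(t)_c$ for some $c\subset B$.
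For $e\in\{0,1\}$, the set
\[
S_e=\{z\in\BB_x\mid Y\in p^{-e}M_z\}
\]
is a closed convex subcomplex, and $S_0\subset S_1$.
By the choice of $t$, we have $Y\in\h^\perp+p^{t'}M_{c'}$ for every $c'\subset B'$.
Hence the $Y$-part of the target is the relative chain complex $C_*(S_1\cap B',S_0\cap B')\otimes\pi_Y$,
and the $Y$-part of our map factors through $C_*(S_1\cap B,S_0\cap B)\otimes\pi_Y$.

Let $\mathbb D\subset\BB_x$ be the closed ball of radius $R+D$ about $y$.
It is convex, and $B\subset\mathbb D\subset B'$.
So the map on homology factors through the singular homology of the pair $(S_1\cap\mathbb D,S_0\cap\mathbb D)$.
By Lemma \ref{move}, applied at a vertex of $c$, the set $S_0\cap\mathbb D$ is nonempty.
Both members of the pair are thus nonempty and convex, and its homology vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
The terms of $Q$ are projective, and homology commutes with filtered colimits.
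So it suffices to show that $Q_H$ is acyclic for all large $r$.

Let $d=\dim\BB_x$ and $R_i=i(D+2\rho)$.
Put $t_{d+1}=0$.
For $i=d,\dots,0$, let $t_i\geq t_{i+1}$ be given by Lemma \ref{local} for $R=R_i+\rho$ and $t'=t_{i+1}$.
Let $r$ be large enough for these $d+1$ applications.
We construct $H$-equivariant maps
\[
s_i\colon Q(t_0)_i\rightarrow Q(t_{i+1})_{i+1}\qquad(0\leq i\leq d)
\]
such that $\partial s_i+s_{i-1}\partial$ is the inclusion, where $s_{-1}=0$,
and such that $s_i(Q(t_0)_c)$ is supported in $B(y,R_{i+1})$ for some vertex $y$ of $c$.

Suppose that $s_{i-1}$ has been constructed.
Let $c$ represent an $H$-orbit of $i$-simplices, and let $y$ be a vertex of $c$.
For $v\in Q(t_0)_c$, the chain $v-s_{i-1}\partial v$ is a cycle in $Q(t_i)|_{B(y,R_i+\rho)}$.
By Lemma \ref{local}, it is the boundary of a chain $s_i(v)$ in $Q(t_{i+1})|_{B(y,R_{i+1})}$,
which we may choose linearly in $v$.
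The group $H_c$ fixes $y$ and acts on these spaces through a finite quotient.
After averaging, $s_i$ is $H_c$-equivariant on $Q(t_0)_c$,
and it extends $H$-equivariantly to the orbit of $c$.

Thus the inclusion $Q(t_0)\rightarrow Q$ is $H$-equivariantly null-homotopic.
By \eqref{coinv}, it induces an isomorphism on coinvariants.
Therefore $Q_H$ is acyclic.
\end{proof}

\begin{rem}\label{multiple}
The finite length of $\pi$ was used only in Lemma \ref{howe}, and only for finitely many $(y,n)$.
So the quasi-isomorphism also holds for a representation whose restriction to some open subgroup
is a direct sum of copies of the restriction of a finite length representation.
\end{rem}

\section{Local Langlands correspondence and multiplicities}\label{sec.LLC}
To deduce Theorem \ref{main1}, we determine the Shintani descent of $\Pi(\phi,s)$.
Characters are multiplicative in products of groups,
so in the first two subsections we take $\G=\U_N$ and $l=2$.

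\subsection{Local Langlands correspondence for $\U_N$}
We have $\HH^1(F,\G)=\{\pm1\}$ and $\HH^1(E,\G)=1$.
The Kottwitz sign of $\G_b$ is $b^{N-1}$.
Fix a pinning of $\G$ over $\oo_F$ and a character of $F$ of conductor $\oo_F$.
They give a Whittaker datum for $G$ and a $\sigma$-stable one for $\G(E)$,
which normalize the transfer factors and the intertwining operators.

A tempered parameter $\phi$ is conjugate self-dual of sign $(-1)^{N-1}$.
Let $s\in S_\phi$ satisfy $s^2=1$, and put $N^\pm=\dim\phi^\pm$.
Then
\[
\phi'=(\phi^+\otimes\chi^{N^-},\ \phi^-\otimes\chi^{N^+})
\]
is a parameter for $\G'=\U_{N^+}\times\U_{N^-}$.
The group $\G'$ belongs to two unramified endoscopic data, which depend only on $(N^+,N^-)$.
The first is the datum for $\G$ given by $s\in\widehat G$, which sends $\phi'$ to $\phi$.
The second is the datum for the twisted space $\G(E)\sigma$ given by $(s,1)\in\widehat G\times\widehat G$,
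which sends $\phi'$ to $\phi^+\oplus(\phi^-\otimes\chi)$.
Let $\Pi^0(\phi,s)$ be the representation of $\GL_N(E)$ with the latter parameter,
with the Whittaker normalized action of $\sigma$.
Note that
\begin{equation}\label{sign}
\Pi(\phi,s)=\Pi^0(\phi,(-1)^{N-1}s).
\end{equation}

\begin{thm}[{\cite[Theorems 2.5.1, 3.2.1]{Mok}, \cite[Theorem 1.6.1]{KMSW}}]\label{LLC}
We have $b(\eta)=\eta(-1)$.
Let $S\Theta_{\phi'}$ be the stable character of $\phi'$.
\begin{enumerate}
\item
The transfer of $S\Theta_{\phi'}$ to $G_b$ is
$b^{N-1}\sum_{b(\eta)=b}\eta(s)\Theta_{\pi(\phi,\eta)}$.
\item
Its twisted transfer to $\G(E)\sigma$ is $\Theta_{\Pi^0(\phi,s)}$.
\item
If $\phi$ is unramified, then $\pi(\phi,\one)$ is the unique member of the packet of $G$
with a nonzero $\G(\oo_F)$-fixed vector.
\end{enumerate}
\end{thm}

\subsection{Shintani descent of $\Pi(\phi,s)$}
Let $\Delta_b$ and $\tl\Delta$ be the transfer factors for $G_b$ and $\G(E)\sigma$.
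The following is a case of Kottwitz's comparison of transfer factors; see \cite[Section 5.6]{KS2}.
We include an argument which does not depend on sign conventions.

\begin{lem}\label{factor}
There is a nonzero constant $C$ such that $\tl\Delta(\gamma',\tl\delta)=C\Delta_b(\gamma',\gamma)$
whenever $\delta\leftrightarrow(b,\gamma)$ and $\gamma'\in G'$ has the same characteristic polynomial as $\gamma$.
\end{lem}
\begin{proof}
Fix $\gamma'$, and take $\gamma_0\in G$ with the same characteristic polynomial.
Let $\T$ be the centralizer of $\gamma_0$.
Since $\HH^1(L,\T)=1$, each pair $(\tau_b,\gamma)$ in question is $\G(L)$-conjugate to $(t\sigma,\gamma_0)$
with $t\in\T(L)$, and these pairs are classified by $[t]\in\HH^1(F,\T)$.
By Lemma \ref{norm}, so are the classes of $\tl\delta$.
On both sides, the invariant measuring the relative position of two stably conjugate elements
is the difference of their classes $[t]$; cf.\ \cite{K1}.
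Both factors are therefore proportional to the sign $\pair{[t],s}$.
For $\Delta_b$ this is the definition of the factors for pure inner forms,
and for $\tl\Delta$ it is \cite[Theorem 5.1.D]{KS1}.
Hence their ratio $C(\gamma')$ depends only on $\gamma'$.

Let $f_b$ and $\tl f$ be attached to $\Xi=\G(L)/\G(\oo_L)$, with $\dim=0$.
By Lang's theorem, $f_1$ and $\tl f$ are the normalized characteristic functions of $\G(\oo_F)$ and $\G(\oo_E)\sigma$,
and $f_{-1}=0$.
Proposition \ref{FL} (1) gives
\[
\sum_{\tl\delta}\tl\Delta(\gamma',\tl\delta)O_{\tl\delta}(\tl f)
=C(\gamma')\sum_\gamma\Delta_1(\gamma',\gamma)O_\gamma(f_1).
\]
The twisted and the ordinary fundamental lemmas hold for all $p$ \cite{Ngo,Ha,LMW,LW}.
They say that each of the two sums is a fixed nonzero multiple
of the stable orbital integral of $\one_{\G'(\oo_F)}$ at $\gamma'$.

It remains to see that this integral is nonzero,
i.e., that the stable class of $\gamma'$ meets $\G'(\oo_F)$.
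Consider one component $\gamma''$ of $\gamma'$.
Write $E[\gamma'']=R\otimes_FE$,
where $R$ is the fixed algebra of the semilinear involution which inverts $\gamma''$.
Let $\oo_R$ be the maximal order of $R$, and let $a$ generate its inverse different.
Since $E/F$ is unramified, $\oo_R\otimes\oo_E$ is the maximal order of $E[\gamma'']$,
and it is self-dual for the hermitian form $\tr_{E[\gamma'']/E}(au\overline v)$.
The compact element $\gamma''$ preserves this form and this lattice, as required.
\end{proof}

\begin{prop}\label{Sh}
The family $\pi_b=\sum_{b(\eta)=b}\eta(s)\pi(\phi,\eta)$ is a Shintani descent of $\Pi(\phi,s)$.
\end{prop}
\begin{proof}
By the Weyl integration formula, the value at $\gamma$ of the transfer in Theorem \ref{LLC} (1) is
\[
\sum_{\gamma'}\frac{D(\gamma')}{D(\gamma)}\Delta_b(\gamma',\gamma)S\Theta_{\phi'}(\gamma'),
\]
where $\gamma'$ runs over the stable classes in $G'$ with the characteristic polynomial of $\gamma$.
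The twisted transfer is given, up to a constant, by the same sum with $\tl\Delta$ and $D(\tl\delta)$.
By \eqref{disc} and Lemma \ref{factor}, there is a constant $C'$ depending only on $(N^+,N^-)$ such that
\begin{equation}\label{id}
\Theta_{\Pi^0(\phi,s)}(\tl\delta)=C'\sum_{b(\eta)=b}\eta((-1)^{N-1}s)\,\Theta_{\pi(\phi,\eta)}(\gamma)
\qquad\text{for }\delta\leftrightarrow(b,\gamma).
\end{equation}
To compute $C'$, take for $\phi$ the sum of $N$ copies of $\chi^{N-1}$,
and apply Proposition \ref{FL} (2) to $\Xi=\G(L)/\G(\oo_L)$.
The Whittaker functional of $\Pi^0(\phi,s)$ is nonzero on the spherical vector, so $\sigma$ fixes this vector.
Hence the left hand side is $1$.
By Theorem \ref{LLC} (3), the right hand side is $C'$.
Thus $C'=1$, and the proposition follows from \eqref{sign} and \eqref{id}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Since $\HH^1(E,\G)=1$, Theorem \ref{BC} and Proposition \ref{Sh} give
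\begin{equation}\label{fourier}
\Lef(\X(E),\Pi(\phi,s))=\sum_\eta\eta(s)\,\EP(X_{b(\eta)},\pi(\phi,\eta)).
\end{equation}
Now apply Fourier inversion on the elementary abelian $2$-group $A_\phi$.
\end{proof}

\subsection{Supercuspidal representations}
We pass from Euler--Poincar\'e characteristics to periods by means of the following lemma.

\begin{lem}\label{family}
Suppose that $\G(E)$ is a product of general linear groups.
Let $\Pi=\Ind(\varrho)$ be parabolically induced
from an irreducible supercuspidal representation $\varrho$ of a Levi subgroup $M$.
\begin{enumerate}
\item
If $\HH_0(\X(E),\Pi)=0$, then $\HH_i(\X(E),\Pi)=0$ for all $i$.
\item
If $\varrho$ is unitary and the assumption of Theorem \ref{main2} (3) holds,
then $\HH_i(\X(E),\Pi)=0$ for $i>0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $M^0$ be generated by the compact subgroups of $M$, and let $R=\C[M/M^0]$, a Laurent polynomial ring.
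By a theorem of Bernstein, $\Pi_R=\Ind(\varrho\otimes R)$ is projective \cite[VI.10.1]{Re}.
Hence so is its restriction to any closed subgroup.
Its restriction to the standard maximal compact subgroup is $\Pi\otimes R$.
So $\Pi_R$ is free over $R$,
and its spaces of vectors fixed by compact open subgroups are finitely generated over $R$.
By Remark \ref{multiple}, the $R$-module $\MM=\HH_0(\X(E),\Pi_R)$ is finitely generated.

Let $\mu$ be an unramified character of $M$, and let $\C_\mu$ be the corresponding $R$-module.
Tensoring a free resolution of $\C_\mu$ with $\Pi_R$, we get
\[
\HH_i(\X(E),\Ind(\varrho\otimes\mu))=\mathrm{Tor}_i^R(\MM,\C_\mu).
\]
Now (1) follows from Nakayama's lemma.
In (2), the representation $\Ind(\varrho\otimes\mu)$ is irreducible and tempered for unitary $\mu$.
So $\MM$ has one-dimensional fibers on a Zariski dense set containing $\mu=1$.
Its localization at $\mu=1$ is therefore cyclic with full support, hence free.
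\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Under our assumption on $\phi$, every $\pi(\phi,\eta)$ is supercuspidal \cite{Mo}.
The center of $G_b$ is compact, so these representations are projective and their higher homology vanishes.
This proves (1).
Taking $s=1$ in \eqref{fourier}, we obtain
\[
\sum_\eta m(\eta)=\Lef(\X(E),\Pi(\phi,1)).
\]
Each $\Pi(\phi,s)$ is induced from a unitary supercuspidal representation.
So (2) follows from Lemma \ref{family} (1).
In (3), Lemma \ref{family} (2) shows that $\Lef(\X(E),\Pi(\phi,s))$ is the sign by which $\sigma$ acts on the period.
The non-negative integer $\sum_\eta m(\eta)$ is thus $\pm1$, so it is $1$.
The last assertion is then \eqref{fourier}.
\end{proof}

\begin{rem}
For $\X=(\U_n\times\U_{n+1})/\U_n$ and any tempered $\phi$,
the space $\bigoplus_i\HH_i(\X(E),\Pi(\phi,s))$ is one-dimensional by \cite[Theorem 4.1]{CS}.
Parseval's identity and \eqref{fourier} give $\sum_\eta\EP(X_{b(\eta)},\pi(\phi,\eta))^2=1$.
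Together with the vanishing of higher Ext groups \cite{Ch},
this recovers, for unramified $E/F$, Beuzart-Plessis' theorem
that a tempered Vogan packet has exactly one distinguished member.
\end{rem}

The same reasoning applies to general linear groups, with $E/F$ unramified of any degree.

\begin{cor}
Let $\X$ be a spherical variety of $\GL_N$ whose stabilizers have finite intersection with the center.
Let $\pi$ be an irreducible unitary supercuspidal representation of $\GL_N(F)$, and let $\Pi$ be its base change.
\begin{enumerate}
\item
If $m(X,\pi)>0$, then $m(\X(E),\Pi)>0$.
\item
If $\Pi$ is supercuspidal, then $m(X,\pi)\leq m(\X(E),\Pi)$, with equality when $m(\X(E),\Pi)\leq1$.
\end{enumerate}
\end{cor}
\begin{proof}
An irreducible supercuspidal representation is a direct summand of a representation
compactly induced from an open subgroup which is compact modulo the center.
Such subgroups meet the stabilizers in compact groups.
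So the restriction to a stabilizer is projective, and Theorem \ref{BC} gives $m(X,\pi)=\Lef(\X(E),\Pi)$.
Since $\Pi$ is induced from a supercuspidal representation \cite[Chapter 1, Section 6]{AC},
Lemma \ref{family} (1) implies (1).
In (2), the non-negative integer $m(X,\pi)$ is the trace of an operator of finite order on $\HH_0(\X(E),\Pi)$.
\end{proof}

\appendix
\section{Nilpotent covectors on spherical varieties}\label{app}
The following lemma was used in Lemma \ref{move}.
It belongs to Knop's theory of the moment map \cite{Kn}, and we give a direct proof.

\begin{lem}\label{unstable}
Let $\H\subset\G$ be a reductive spherical subgroup over a field $k$ of characteristic $0$,
and let $Y\in\h^\perp(k)$ be nilpotent.
Then there is a cocharacter $\lambda$ of $\H$ over $k$ such that $\lim_{t\to0}\lambda(t)Y=0$.
\end{lem}
\begin{proof}
By Kempf's rational form of the Hilbert--Mumford criterion \cite[Corollary 4.3]{Ke},
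it suffices to show that $P(Y)=0$
for every homogeneous $\H$-invariant polynomial $P$ of positive degree on $\h^\perp$.
For this we may assume that $k$ is algebraically closed.

Put $\X=\G/\H$, and view $P$ as a $\G$-invariant function on $T^*\X=\G\times^{\H}\h^\perp$.
For $Z\in\g$, let $\mu_Z$ be the Hamiltonian of $Z$ on $T^*\X$.
Then $\{P,\mu_Z\}=0$.
Choose a Borel subgroup $\mathbf B$ such that $Y$ vanishes on its Lie algebra $\mathfrak b$.
Let $I$ be the ideal generated by the $\mu_Z$ for $Z\in\mathfrak b$.
Its zero set $\Lambda$ contains $Y$, and it is the union of the conormal bundles of the $\mathbf B$-orbits in $\X$.
There are finitely many such orbits \cite{Br}.
Hence each irreducible component of $\Lambda$ is the closure of a conormal bundle.
In particular, it is Lagrangian and meets the zero section.

The derivation $\{P,\cdot\}$ preserves $I$.
In characteristic $0$, it therefore preserves the minimal primes of $I$.
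So the Hamiltonian vector field of $P$ is tangent to each component of $\Lambda$.
As the components are isotropic, $dP$ restricts to zero on their smooth loci.
Thus $P$ is constant on each component.
Since $P$ vanishes on the zero section, we get $P|_\Lambda=0$.
\end{proof}

\end{document}
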